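\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf R}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Non-radial waves at the critical regularity]{Global well-posedness at the
critical regularity for non-algebraic defocusing wave equations on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $u_{tt}-\Delta u+|u|^{p-1}u=0$ is globally well-posed in the
scale-invariant Sobolev space on $\R^3$ when $25/7<p<5$, for data of any size and
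with no symmetry. This was known for radial data. The proof uses the $I$-method
for non-algebraic powers, with a modified energy that is almost conserved for all
time. The main new ingredient is a spacetime estimate of interaction Morawetz
type for the wave equation, valid for all $3<p<5$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the Cauchy problem
\begin{equation}\label{nlw}
\Box u+F(u)=0,\qquad u[0]=(u_0,u_1)
\end{equation}
on $\R^{1+3}$. Here $\Box:=\partial_t^2-\Delta$, $F(u):=|u|^{p-1}u$, $3<p<5$, and
$u[t]:=(u(t),u_t(t))$. Put $\HH^s:=\dot H^s\times\dot H^{s-1}$. The scaling
\begin{equation}\label{scaling}
u_\lambda(t,x):=\lambda^{2/(p-1)}u(\lambda t,\lambda x)
\end{equation}
preserves the equation and the $\HH^{s_c}$ norm, where
$s_c:=\frac32-\frac2{p-1}\in(\frac12,1)$. It multiplies the conserved energy
\[
E(u):=\int\frac12u_t^2+\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}\,dx
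\]
by $\lambda^\kappa$, where $\kappa:=\frac{5-p}{p-1}\in(0,1)$.

Problem \eqref{nlw} is locally well-posed in $\HH^{s_c}$ \cite{ls}, and solutions
of finite energy are global \cite{gv}. It has long been expected that all data in
$\HH^{s_c}$ give global solutions, although no conservation law is available at
this regularity. Kenig, Ponce and Vega \cite{kpv} proved global well-posedness
above a regularity threshold lying strictly between $s_c$ and $1$. For the cubic
equation see also \cite{gp}, \cite{bc}, \cite{roy}. Dodson reached the critical
regularity, with scattering, for \emph{radial} data (\cite{d-cubic} for $p=3$,
\cite{d-p} for $3<p<5$). Without symmetry, Dodson, Lawrie, Mendelson and Murphy
\cite{dlmm} proved global existence and scattering \emph{assuming} that the
$\HH^{s_c}$ norm stays bounded; the radial case of this is in \cite{shen}.

Our first result has neither assumption. Let $I_N$ be a smooth Fourier cutoff to
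frequencies $|\xi|\lesssim N$.

\begin{theorem}\label{main-1}
Let $25/7<p<5$. Then \eqref{nlw} is globally well-posed in $\HH^{s_c}$. For each
solution there are $N$ and $C$ such that, for all $t\in\R$,
\[
E(I_Nu(t))+\|(1-I_N)u[t]\|_{\HH^{s_c}}\le C,\qquad
\|u[t]\|_{\HH^{s_c}}\le C(1+|t|).
\]
Moreover $(1-I_N)u\in L^{2p-2}(\R^{1+3})$, and $I_Nu\in L^q(\R^{1+3})$ for every
$q>p+3$.
\end{theorem}

For example, $\Box u+|u|^3u=0$ is globally well-posed in
$\dot H^{5/6}\times\dot H^{-1/6}$. We do not treat $3<p\le25/7$, and we do not
prove scattering of the low frequencies. We do not expect $25/7$ to be a true
threshold.

The argument starts from the idea of Colliander, Keel, Staffilani, Takaoka and Tao
\cite{ckstt} for Schr\"odinger equations with non-algebraic powers. One estimates
the commutator $F(Iu)-IF(u)$, and hence the increment of the modified energy
$E(Iu)$, by Taylor expansion and Strichartz estimates alone. The $L^{p+1}$ norm in
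the energy is used to control the low frequencies. In \cite{ckstt} the increment is
estimated on short intervals and then summed, which confines the method to
regularities near the energy class. We estimate it once, on the whole time axis.

This requires two further tools. The first is a Strichartz estimate for potentials
controlled only by their flux through light cones. Long-time estimates for high
frequencies, driven by the energy of the low ones, are due to Dodson \cite{d-I} for
radial cubic waves and to Su and Zhao \cite{sz} for the non-radial cubic
Schr\"odinger equation. A polynomial non-linearity cannot create very high
frequencies from low ones in one step, but our $F$ can. We therefore also need
decay of the low frequencies, in terms of their energy alone. For exact solutions,
the basic estimate is our second result.

\begin{theorem}\label{main-2}
Let $3<p<5$. If $u$ solves \eqref{nlw} with finite energy $E$, then for every cube
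$Q\subset\R^{1+3}$ of side $T$,
\[
\iint_Q|u|^{p+3}\,dx\,dt\le C_pE^2\log^{C_p}(2+TE^{1/\kappa}).
\]
\end{theorem}

Iterating the local theory gives only a bound linear in $T$. We prove Theorem
\ref{main-2} with the two-point functional of \cite{ckstt-im}, with energy in place
of mass. For waves its derivative has no evident sign, but the stress-energy tensor
becomes almost positive when averaged over a large scale. (Large-scale consequences
of the conservation of this tensor were used in one dimension by Lindblad and Tao
\cite{lt}. For positive divergence-free tensors see Serre \cite{serre}.) The
resulting inequality bounds the rest masses of large pieces of the solution. We
pass to the rest frame of each piece, much as Kenig and Merle \cite{km} remove the
momentum of a whole solution, and induct on the scale. To remove the logarithm in
the application we let the scale of the weight depend on time, a device used for
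Schr\"odinger equations in \cite{d-foc}.

\section{Preliminaries: Notation and local theory}

Implicit constants depend only on $p$ and on fixed exponents and cutoffs, never on
the length of a time interval. We write $\partial=(\partial_t,\nabla)$,
$|D|=\sqrt{-\Delta}$, and $\|\cdot\|_r$ for the spacetime $L^r$ norm.

Fix a smooth even $\varphi$, non-increasing on $[0,\infty)$, equal to $1$ on
$[-1,1]$ and supported in $[-2,2]$. Let $P_{\le K}$ have symbol $\varphi(|\xi|/K)$,
and put $P_{>K}:=1-P_{\le K}$ and $P_K:=P_{\le K}-P_{\le K/2}$. Frequency sums are
dyadic. We set $I_N:=P_{\le N}$ and $I:=I_1$. The kernel $k$ of $I$ is a Schwartz
function of integral one whose other moments all vanish.

We use the following standard facts.

\emph{Critical solutions} (\cite{ls}; see also \cite{dlmm}). Data in $\HH^{s_c}$
have a unique maximal solution with $u[\cdot]\in C\HH^{s_c}$, $u\in L^{2p-2}$ and
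$|D|^{s_c-1/2}u\in L^4$ on compact subintervals of the lifespan. On such intervals
it depends continuously on the data. If the lifespan has a finite endpoint, the
$L^{2p-2}$ norm diverges there.

\emph{Energy solutions} (\cite{gv}, \cite[Chapter 3]{tao}). For $G\in L^1_tL^2_x$
and data in $(\dot H^1\cap L^{p+1})\times L^2$, the equation
\begin{equation}\label{forced}
\Box v+F(v)=G
\end{equation}
has a unique global solution which is continuous in this space and has
$F(v)\in L^1_{t,\mathrm{loc}}L^2_x$. We call it an energy solution. These solutions
have finite speed of propagation. If $G=0$ and $E(v)\le1$, then $\|v\|_8\lesssim1$
on time intervals of length one.

For an energy solution let $e$ be the energy density, and put
\[
j:=-v_t\nabla v,\qquad \LL:=v_t^2-e,\qquad S:=\nabla v\otimes\nabla v+\LL\,\Id .
\]
Then $|j|\le e$ and $|S|\lesssim e$. In the sense of distributions,
\begin{gather}
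\partial_te+\dive j=Gv_t,\qquad \partial_tj+\dive S=-G\nabla v,\label{cons}\\
\begin{split}
2\LL&=\tfrac12\Box(v^2)+\tfrac{p-1}{p+1}|v|^{p+1}-Gv,\\
\tr S-e&=\tfrac12\Box(v^2)+\tfrac{p-3}{p+1}|v|^{p+1}-Gv.
\end{split}\label{virial}
\end{gather}
Suppose the data and $G$ have compact support and $G$ is bounded. Then every
Lorentz transform of $v$ is an energy solution with the transformed forcing. The
vector $(\int e,\int j)$, computed before the forcing acts, transforms as a
four-vector. For classical solutions this is the divergence theorem. The general
case follows by approximation, since the energy bound gives uniform local
Strichartz bounds in the new frame.

We measure a solution of \eqref{forced} by
\[
\MM(v):=\sup_tE(v(t))+\iint|G||\partial v|,\qquad
h:=\min\big(|v|^{1-p}G^2,\ |G|^{(p+1)/p}\big).
\]
Note that
\begin{equation}\label{G-h}
|G|\le|v|^{(p-1)/2}h^{1/2}+h^{p/(p+1)}.
\end{equation}

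\section{Preliminaries: Strichartz spaces adapted to light cones}

In this section all functions live on a slab $[0,T]\times\R^3$. Put
$d(t,x):=\big||t|-|x|\big|$ and define
\begin{gather*}
\|g\|_Z:=\sup_{z_0\in\R^{1+3}}\|g\|_{L^4(\{z:\,d(z-z_0)\le1\})},\\
\|f\|_X:=\sup_{\|g\|_Z\le1}\|gf\|_2,\qquad
\|H\|_Y:=\sup_{\|f\|_X\le1}\|Hf\|_1 .
\end{gather*}
These norms are monotone in the absolute value of the function and invariant under
spatial translations. Spatial convolution with an $L^1$ kernel is therefore bounded
on them. Since $\|g\|_Z\le\|g\|_4$, we have
\begin{equation}\label{basic}
\|f\|_4\le\|f\|_X,\qquad \|H\|_Y\le\|H\|_{4/3},\qquad
\|gH\|_Y\le\|g\|_Z\|H\|_2 .
\end{equation}
For a time interval $J$ with $|J|\le1$, the H\"older and Sobolev inequalities on
unit cubes give
\begin{equation}\label{short}
\|1_Jf\|_X\lesssim|J|^{1/4}\sup_{t\in J}(\|f(t)\|_{H^1}+\|f_t(t)\|_{H^1}).
\end{equation}

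The next lemma follows from the complex interpolation of Strichartz \cite{str},
with a weighted bound at one endpoint in the manner of \cite{cs}.

\begin{lemma}\label{strich}
Let $0<\omega\le2$, and let $\phi$ have spatial Fourier support in
$|\xi|\ge\omega/2$. Then
\[
\omega^{1/4}\|\phi\|_X+\sup_t\|\phi[t]\|_{\HH^{1/2}}
\lesssim\|\phi[0]\|_{\HH^{1/2}}+\omega^{-1/4}\|\Box\phi\|_Y .
\]
\end{lemma}

\begin{proof}
Let $\psi(\rho):=1-\varphi(4\rho)$. For $0\le\operatorname{Re}\zeta\le2$, let
$U_\zeta$ be convolution in time with
\[
(2-\zeta)\frac{t_+^{\zeta-1}}{\Gamma(\zeta)}\,e^{it|D|}|D|^{-\zeta}\psi(|D|/\omega).
\]
This is an analytic family of admissible growth. When $\zeta=i\gamma$ its spacetime
symbol is bounded by $Ce^{C|\gamma|}$.

Next let $\zeta=2+i\gamma$, and first take $\omega=1$. The kernel of $U_\zeta$ is
\[
\frac{c\gamma\,t_+^{1+i\gamma}}{\Gamma(\zeta)|x|}\big(a(t+|x|)-a(t-|x|)\big),\qquad
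a(s):=\int_0^\infty e^{is\rho}\rho^{-1-i\gamma}\psi(\rho)\,d\rho .
\]
Splitting the integral at $\rho=1/|s|$ and integrating by parts gives
$|\gamma a(s)|+|sa'(s)|\lesssim\langle\gamma\rangle^C\langle s\rangle^{-2}$. We use
the bound on $a$ when $|x|\ge t/2$, and the bound on $a'$ otherwise. After
rescaling, the kernel for general $\omega$ is
$O(e^{C|\gamma|}\langle\omega d\rangle^{-2})$.

Let $g_1,g_2\ge0$ be simple functions with $\|g_i\|_Z\le1$. Covering spacetime by
time translates of $\{d\le1\}$, we find
\[
\sup_{z_0}\int\langle\omega d(z-z_0)\rangle^{-2}g_i(z)^4\,dz\lesssim\omega^{-1}.
\]
By Cauchy--Schwarz,
\[
\iint g_1(z)^2|f(z')|\cdot g_2(z')^2|H(z)|\,\langle\omega d(z-z')\rangle^{-2}\,dz\,dz'
\lesssim\omega^{-1}\|f\|_2\|H\|_2 .
\]
Thus $g_1^\zeta U_\zeta g_2^\zeta$ has $L^2$ operator norm $O(e^{C|\gamma|})$ on the
left edge of the strip and $O(e^{C|\gamma|}\omega^{-1})$ on the right edge. Stein's
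interpolation theorem gives $\|g_1U_1g_2\|_{L^2\to L^2}\lesssim\omega^{-1/2}$.

It follows that $\|U_1^*(gf)\|_X\lesssim\omega^{-1/2}\|g\|_Z\|f\|_2$. By duality,
$\|U_1H\|_X\lesssim\omega^{-1/2}\|H\|_Y$. The operator
$W:=e^{it|D|}|D|^{-1/2}\psi(|D|/\omega)^{1/2}$ satisfies $WW^*=U_1+U_1^*$. Hence
$W:L^2_x\to X$ and $W^*:Y\to L^2_x$ have norm $O(\omega^{-1/4})$. The same bounds
hold with $e^{-it|D|}$, and Duhamel's formula finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main-1}}

Throughout this section $25/7<p<5$. We use the following variant of Theorem
\ref{main-2}, which is proved in Section \ref{second}.

\begin{proposition}\label{global}
Let $3<p<5$ and $q>p+3$, and let $M>0$ be sufficiently small. Let $v$ be an energy
solution of \eqref{forced} with $G$ supported in $\Omega=[0,T]\times\R^3$. Suppose
that $\MM(v)+\|h\|_1\le M$, and that $|v|+|\partial v|+|G|\lesssim M^{1/2}$ on
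$\Omega$. Then $\iint_\Omega|v|^q\lesssim M^2$.
\end{proposition}

\medskip\noindent\textbf{Step 0. The almost conservation law.}
Write $v:=Iu$ and $w:=u-v$. Then $v$ solves \eqref{forced} with the commutator
\[
G=F(Iu)-IF(u)
\]
as its forcing.

\begin{lemma}\label{almost}
Let $\eta>0$ be sufficiently small. Let $u$ solve \eqref{nlw} with data in
$H^1\times L^2$ such that
\begin{equation}\label{data}
E(v(0))^{1/2}+\|w[0]\|_{\HH^{s_c}}\le\eta^2 .
\end{equation}
Then on all of $\R^{1+3}$, for each $q>p+3$,
\[
\sup_tE(v(t))\le\eta^2,\qquad \|v\|_q^q\lesssim\eta^4,\qquad
\sup_t\|w[t]\|_{\HH^{s_c}}+\|w\|_{2p-2}\lesssim\eta .
\]
\end{lemma}

\medskip\noindent\textbf{Step 1. The lemma implies the theorem.}
Let $u[0]\in\HH^{s_c}$, and rescale by \eqref{scaling} with $\lambda=1/N$. For
$s>s_c$, dominated convergence gives
\[
\|Iu_\lambda[0]\|_{\HH^s}=N^{s_c-s}\|I_Nu[0]\|_{\HH^s}\to0,\qquad
\|P_{>1}u_\lambda[0]\|_{\HH^{s_c}}\to0
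\]
as $N\to\infty$. Use this with $s=1$, and with $s=\frac32-\frac3{p+1}>s_c$ for the
potential energy. After rescaling we may then assume that \eqref{data} holds for
all the truncated data $P_{\le n}P_{>1/n}u[0]$. These lie in $H^1\times L^2$ and
converge to $u[0]$ in $\HH^{s_c}$.

Lemma \ref{almost} applies to the corresponding solutions. By Bernstein's
inequality $|v|^{2p-2}\lesssim|v|^{p+1}$, so their $L^{2p-2}$ norms on
$[-T,T]\times\R^3$ are $O(1+T)$. By continuous dependence and Fatou's lemma, this
bound and those of the lemma hold for $u$ throughout its lifespan. Hence $u$ is
global.

Finally, $w(t)$ is bounded in $H^{s_c}\subset L^p_x$, so $F(u(t))$ is bounded in
$L_x^{(p+1)/p}+L^1_x$. The operator $I$ maps this space to $\dot H^{s_c-1}$.
Duhamel's formula for $Iu$ then gives the linear growth bound.

\medskip\noindent\textbf{Step 2. The bootstrap, and bounds on $v$.}
We now prove Lemma \ref{almost}. By time reversal it suffices to work on
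$[0,T]\times\R^3$ for arbitrary $T$. Put $\sigma:=s_c-\frac12\in(0,\frac12)$ and
\[
c_K:=\|P_Ku\|_X+\sup_t\|P_Ku[t]\|_{\HH^{1/2}},\qquad
\WW^2:=\sum_{K\ge2}K^{2\sigma}c_K^2 .
\]
We assume that
\begin{equation}\label{boot}
\sup_tE(v(t))+\iint(|G||\partial v|+h)\le\eta^2,\qquad
\|\nabla^2v\|_X+\WW\le\eta .
\end{equation}
We shall improve the right-hand sides to $O(\eta^3)$ and $O(\eta^2)$ respectively.

This suffices, because \eqref{boot} holds strictly at $T=0$ and the left-hand sides
are continuous in $T$. For the first, note that $G\in C_t(L^2\cap L^{(p+1)/p})$. For
the second, use \eqref{short} and the qualitative bound $c_K\le C(u,T)K^{-1/2}$.
That bound follows from the homogeneous case of Lemma \ref{strich} and
$F(u)\in L^1_tL^2_x$.

We have $\|P_Ku\|_4\le c_K$ and $\|P_Ku\|_\infty\lesssim Kc_K$, and
$\sigma=1-\frac4{2p-2}$. The Littlewood--Paley inequality therefore gives
\begin{equation}\label{w}
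\|w\|_X+\|w\|_r+\sup_t\|w[t]\|_{\HH^{s_c}}\lesssim\eta\qquad(4\le r\le2p-2).
\end{equation}
Bernstein's inequality, the embedding $H^{s_c}\subset L^p_x$ and the equation give
\begin{equation}\label{sup}
|v|+|\partial v|+|\partial^2v|+|G|\lesssim\eta .
\end{equation}
Integrate the first identity in \eqref{cons} over the part of the slab below the
cone $t=t_0\pm|x-x_0|$. The flux density on the cone is at least $|v|^{p+1}/(p+1)$.
Hence the integral of $|v|^{p+1}$ over any such cone is $O(\eta^2)$, and so
\begin{equation}\label{flux}
\big\||v|^{(p+1)/4}\big\|_Z\lesssim\eta^{1/2}.
\end{equation}
Continue $v$ outside the slab as an unforced solution. Proposition \ref{global}
then gives
\begin{equation}\label{Lq}
\|v\|_q^q\lesssim\eta^4\qquad(q>p+3).
\end{equation}

We next claim that
\begin{equation}\label{deriv}
\iint|v|^{\frac{p+1}2}|\nabla^2v|^2+|v|^{\frac{p-3}2}|\partial v|^4
+|\partial v|^{p+1}\lesssim\eta^3 .
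\end{equation}
The first term is bounded by \eqref{boot} and \eqref{flux}. The same bound holds
with $v_{tt}=\Delta v-F(v)+G$ in place of $\nabla^2v$, by \eqref{Lq} and because
$G^2\le h$. Let a prime denote any one of the four coordinate derivatives. For
$a\ge0$ and $b\ge4$, integration by parts gives
\[
\iint|v|^a|v'|^b\lesssim\eta^4+\iint|v|^{a+1}|v'|^{b-2}|v''|,
\]
where $\eta^4$ bounds the boundary terms. By Young's inequality and \eqref{sup},
\[
\iint|v|^a|v'|^b\lesssim\eta^4+\iint|v|^{a+b/2}|v''|^2 .
\]
The choices $(a,b)=(\frac{p-3}2,4)$ and $(0,p+1)$ prove \eqref{deriv}.

\medskip\noindent\textbf{Step 3. The Strichartz norms.}
Write $F(u)=F(v)+\Phi$. By \eqref{basic}, \eqref{w}, \eqref{sup} and \eqref{flux},
\begin{equation}\label{Phi}
\big\|(|v|^{p-1}+|w|^{p-1})f\big\|_Y\lesssim\eta\|f\|_X,\qquad\text{and so}\qquad
\|\Phi\|_Y\lesssim\eta^2 .
\end{equation}

For $A>0$ split $F=F_0+F_1$, where $F_0(z):=F(z)\varphi(z/A)$. Then
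\begin{align*}
|\nabla^2F_0(v)|&\lesssim A^{\frac{p-3}2}|v|^{\frac{p+1}4}
\big(|v|^{\frac{p+1}4}|\nabla^2v|+|v|^{\frac{p-3}4}|\nabla v|^2\big),\\
|F_1(v)|&\le A^{\frac{3p-1}4-\frac q2}|v|^{\frac{p+1}4}|v|^{\frac q2}.
\end{align*}
From \eqref{basic} and \eqref{flux}--\eqref{deriv} we get
$\|\nabla^2F(v)\|_Y\lesssim\eta^2$ (take $A=1$), and also
\[
\|P_\omega\nabla^2F(v)\|_Y\lesssim\eta^2\big(A^{\frac{p-3}2}
+\omega^2A^{\frac{3p-1}4-\frac q2}\big).
\]
For dyadic $\omega\le2$ choose $A^{p-3}=\omega^{1+2\delta}$. As $\delta\to0$ and
$q\to p+3$, the exponent of $\omega$ in the second term tends to
\[
2-\frac{7-p}{4(p-3)} .
\]
This exceeds $1/2$ exactly when $p>25/7$. We may therefore fix $q$ and a small
$\delta>0$ for which $\|P_\omega\nabla^2F(v)\|_Y\lesssim\eta^2\omega^{1/2+\delta}$.
Since $\Box v=-IF(v)-I\Phi$, Lemma \ref{strich}, \eqref{data} and \eqref{Phi} give
$\|P_\omega\nabla^2v\|_X\lesssim\eta^2\omega^\delta$. Summing in $\omega$,
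\[
\|\nabla^2v\|_X\lesssim\eta^2 .
\]

For the high frequencies, put $f_y:=f(\cdot-y)$ and
$v_*:=|v|+|v_y|+|v_y-v|/|y|$. Since $v$ is band-limited, $v_*$ is dominated by a
superposition of translates of $|v|$ of total mass $O(1)$. Thus $v_*\lesssim\eta$,
and $v_*$ obeys \eqref{flux} and \eqref{Lq}. The mean value theorem gives
\[
|\Phi_y-\Phi|\lesssim(v_*+|w|+|w_y|)^{p-1}|w_y-w|
+|y|\big(v_*^{p-1}|w|+v_*|w|^{p-1}\big).
\]
By \eqref{w} and $p>7/2$,
\[
\|v_*|w|^{p-1}\|_{4/3}\le\|v_*\|_8\|w\|_{8(p-1)/5}^{p-1}\lesssim\eta^2 .
\]
Estimating the other terms as in \eqref{Phi}, we obtain
\[
\|\Phi_y-\Phi\|_Y\lesssim\eta\sum_{K'\ge2}\min(1,K'|y|)c_{K'}+\eta^2|y| .
\]
Integrate this against the kernel of $P_K$, which has mean zero. We also have
$\|P_KF(v)\|_Y\lesssim K^{-2}\eta^2$. For $K\ge2$, Lemma \ref{strich} now yields
\[
c_K\lesssim\|P_Ku[0]\|_{\HH^{1/2}}+\eta\sum_{K'\ge2}\min(1,K'/K)c_{K'}+\eta^2K^{-1}.
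\]
As $0<\sigma<1$, Schur's test gives $\WW\lesssim\eta^2+\eta\WW\lesssim\eta^2$.

\medskip\noindent\textbf{Step 4. The commutator and the energy increment.}
Fix $(t,x)$. Put $\Delta_y:=u(x-y)-v(x)$ and
\[
a_y:=|w(x-y)|+|y|^2\int_0^1|\nabla^2v(x-\theta y)|\,d\theta,\qquad
b_y:=\langle y\rangle|\partial v(x)|+a_y .
\]
Then $|\Delta_y+y\cdot\nabla v(x)|\le a_y$ and $|\Delta_y|\le b_y$. By Taylor's
formula at $v=v(x)$,
\[
F(u(x-y))=F(v)+F'(v)\Delta_y+\tfrac12F''(v)\Delta_y^2+O(|v|^{p-3}b_y^3+b_y^p).
\]
Integrate against $k(y)$. The linear term vanishes because $v=Iu$. In the quadratic
term we may subtract $(y\cdot\nabla v)^2$, since the second moments of $k$ vanish.
Hence
\[
|G|\lesssim\int|k(y)|\big(|v|^{p-2}a_yb_y+|v|^{p-3}b_y^3+b_y^p\big)\,dy .
\]
In particular $|G|\lesssim|v|^{p-2}\int|k|b_y^2+\int|k|b_y^p$. We use the first of
these bounds for $|G||\partial v|$ and the second for $h$. The inequalities of Young
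and Jensen give
\[
|G||\partial v|+h\lesssim
\int|k(y)|\big(|v|^{p-1}a_y^2+|v|^{p-3}b_y^4+b_y^{p+1}\big)\,dy .
\]
By \eqref{boot}, \eqref{w} and \eqref{sup},
$\|a_y\|_X+\|a_y\|_{p+1}\lesssim\langle y\rangle^2\eta$. Together with \eqref{flux}
and \eqref{deriv}, this shows that
\[
\iint(|G||\partial v|+h)\lesssim\eta^3 .
\]
By \eqref{cons}, $E(v(t))=E(v(0))+O(\eta^3)$. Both bounds in \eqref{boot} have been
improved. This proves Lemma \ref{almost}, and so Theorem \ref{main-1} follows from
Proposition \ref{global}.

\section{Proof of Theorem \ref{main-2} and Proposition \ref{global}}\label{second}

In this section $3<p<5$ and $\eps:=\frac{5-p}{3(p+1)}$. By H\"older's inequality,
$E(v)\le1$ implies
\begin{equation}\label{ball}
r^{-2}\int_{|x-x_0|\le r}v^2\,dx\lesssim r^{-3\eps}.
\end{equation}
Put $h_0:=(Gv-\frac{p-3}{p+1}|v|^{p+1})_+$. By \eqref{G-h} and Young's inequality,
$h_0\lesssim h$. Finally, put
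\[
m(t,x,y):=e(t,x)e(t,y)-j(t,x)\cdot j(t,y)\ge0 .
\]
Its integral in $x$ and $y$ is the square of the rest mass of $v$.

\begin{lemma}\label{interaction}
Let $\MM(v)\le1$ and $\|h_0\|_1\le1$. Let $\ell:\R\to[1,\infty)$ be Lipschitz with
$|\ell'|\le1$, and put $R(t,x):=(\ell(t)^2+|x|^2)^{1/2}$. Then
\[
\iiint\frac{\ell(t)^2}{R(t,x-y)^3}\,m\,dx\,dy\,dt
\lesssim1+\int\Big(\ell^{-1-\eps}+\frac{\ell'^2}{\ell}\Big)dt .
\]
\end{lemma}

\begin{proof}
In this proof, subscripts $x,y$ indicate the point of evaluation, and kernels are
evaluated at $(t,x-y)$. Put $B:=\nabla^2R$ and $b:=\ell^2/R^3$, so that
$B\ge b\,\Id$. The functional $\iint\nabla R\cdot j_xe_y\,dx\,dy$ is bounded by $1$.
By \eqref{cons}, its derivative is
\[
\iint B:(S_xe_y-j_x\otimes j_y)+\frac12\iint\partial_t\nabla R\cdot(j_xe_y-j_ye_x)
+O(\nu(t)),
\]
where $\nu(t):=\int|G||\partial v|\,dx$ has integral at most $1$. We have
$|j_xe_y-j_ye_x|^2\le2e_xe_ym$ and $|\partial_t\nabla R|^2\le b\,\ell'^2/\ell$. The
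second term is therefore at most $\frac12\iint bm+C\ell'^2/\ell$ in absolute value.
It now suffices to prove, for each bounded interval $J$, that
\begin{equation}\label{positive}
\int_J\iint\big[B:(S_xe_y-j_x\otimes j_y)-bm\big]\ge-C-C\int_J\ell^{-1-\eps}\,dt .
\end{equation}

Insert a smooth dyadic partition of unity $1=\sum_{r\ge1}\psi(R/r)$, with $\psi\ge0$
supported in $[\frac12,2]$. Put $J_r:=\{t\in J:\ell(t)\le2r\}$. We claim that the
$r$-th piece of the left side of \eqref{positive} is at least
\begin{equation}\label{piece}
-C\big(r^{-1-\eps}|J_r|+r^{-\eps}\big).
\end{equation}
These bounds sum to \eqref{positive}. Let $\rho:=r^{1-\eps}$, and let a bar denote
spacetime convolution with a non-negative mollifier at scale $\rho$.

We first replace $e,j,S$ by $\bar e,\bar j,\bar S$. The $r$-th piece is a sum of
terms
\[
\int_J\iint K(t,x-y)f(t,x)\tilde f(t,y),
\]
where $|f|\lesssim e$ and $\tilde f$ is $e$ or a component of $j$. Here
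$|K|\lesssim r^{-1}$, $|\partial K|\lesssim r^{-2}$, and $K$ vanishes unless
$\ell(t)\le2r$. Translate $f$ and $\tilde f$ independently by $O(\rho)$ in
spacetime. By \eqref{cons}, for $t\in J$,
\[
\Big|\frac d{ds}\int K(t,x-y)\tilde f(t+s,y)\,dy\Big|
\lesssim r^{-2}1_{J_r}(t)+r^{-1}\nu(t+s).
\]
So we can make the two time translations equal at a cost of
$O(\rho r^{-2}|J_r|+\rho r^{-1})$. A change of variables then moves all the
translations onto $1_JK$. This changes $1_JK$ by $O(\rho r^{-2}|J_r|+\rho r^{-1})$
in $L^1_tL^\infty_x$. Both errors are allowed in \eqref{piece}.

Put $\Lambda:=|\overline{\Box(v^2)}|+\overline{h_0}$. By \eqref{virial},
$\bar\LL\ge-\Lambda$ and $\tr\bar S\ge\bar e-\Lambda$. For a unit vector $n$ and
$|\beta|\le1$,
\[
S(n,n)-2\beta\,j\cdot n+\beta^2e=(n\cdot\nabla v+\beta v_t)^2+(1-\beta^2)\LL .
\]
Mollify this identity and then choose $\beta=V\cdot n$, where $V:=\bar j/\bar e$
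(and $V:=0$ if $\bar e=0$). We obtain
\[
\Sigma:=\bar S-\bar e\,V\otimes V+\Lambda\,\Id\ge0,\qquad
\tr\Sigma\ge\bar e(1-|V|^2).
\]
The symmetrization in $x$ and $y$ of
$(\bar S_x+\Lambda_x\Id)\bar e_y-\bar j_x\otimes\bar j_y$ is
\[
\tfrac12\big(\Sigma_x\bar e_y+\Sigma_y\bar e_x
+\bar e_x\bar e_y(V_x-V_y)\otimes(V_x-V_y)\big).
\]
This matrix is non-negative, and its trace is at least
$\bar e_x\bar e_y-\bar j_x\cdot\bar j_y$. Since $B\ge b\,\Id$, the mollified piece
is non-negative apart from the term containing $\Lambda$. By \eqref{ball}, that term
is at most
\[
Cr^{-1}\int_{J_r}\sup_y\int_{|x-y|\le2r}\Lambda\,dx\,dt
\lesssim r^{-1}\big(\rho^{-2}r^{2-3\eps}|J_r|+1\big).
\]
This proves \eqref{piece}.
\end{proof}

We now set up the induction on scale. A set is \emph{causally convex} if it contains
the intersection of its causal future with its causal past. Fix a small
$\delta_0>0$. Call $(v,\Omega)$ \emph{admissible} if
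\begin{itemize}
\item $v$ is an energy solution of \eqref{forced};
\item $\Omega$ is closed and causally convex, and $G=0$ outside $\Omega$;
\item either $G\equiv0$, or $|v|,|G|\le1$ on $\Omega$ and $\|h\|_1\le\delta_0$.
\end{itemize}
Let $\NN(T)$ be the least constant such that
\begin{equation}\label{N-def}
\iint_{Q\cap\Omega}|v|^{p+3}\le\NN(T)\big(M^2+\|h\|_1^2\big)
\end{equation}
whenever $(v,\Omega)$ is admissible, $\MM(v)\le M\le1$, and $Q$ is an axis-parallel
cube of side at most $TM^{-1/\kappa}$.

\begin{lemma}\label{base}
We have $\NN(T)\lesssim1+T$.
\end{lemma}

\begin{proof}
It suffices to bound the integral over $\Omega\cap(J\times\R^3)$, where
$J=[t_0,t_0+\tau M^{-1/\kappa}]$ and $\tau$ is a small constant. Let $\tilde v$ be
the unforced solution with data $v[t_0]$. Rescale to $M=1$, interpolate between
$\|\tilde v\|_8\lesssim1$ and $\|\tilde v\|_{p+1}^{p+1}\lesssim\tau$, and scale back.
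On $J\times\R^3$ this gives, for some $c>0$,
\[
\|\tilde v\|_{p+3}^{p+3}\lesssim M^2,\qquad
\big\||\tilde v|^{p-1}\big\|_2\lesssim\tau^c .
\]
If $G\equiv0$ we are done. Otherwise put $z:=v-\tilde v$. Since $|v|\le1$ on
$\Omega$, we have there
\[
|v|^{p-1}\lesssim|\tilde v|^{p-1}+z^2,\qquad
|v|^{p+3}\lesssim|\tilde v|^{p+3}+z^4 .
\]
For $t\ge t_0$, the function $z$ vanishes outside the causal future of $\Omega$. By
causal convexity, Duhamel's formula for $z$ on $\Omega$ involves only points of
$\Omega$. Let $y(t)$ be the $L^4$ norm of $z$ on $\Omega\cap([t_0,t]\times\R^3)$.
The $L^{4/3}\to L^4$ Strichartz estimate \cite{str}, \eqref{G-h} and $h\le1$ give
\[
y\lesssim(\tau^c+y^2)y+(1+y)\|h\|_1^{1/2}.
\]
For small $\tau$ and $\delta_0$, continuity yields $y\lesssim\|h\|_1^{1/2}$. The
lemma follows.
\end{proof}

\begin{lemma}\label{induct}
Let $(v,\Omega)$ be admissible, $\MM(v)\le M\le1$ and $L\ge1$. Let $\mathcal Q$
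consist of $n$ cubes from the standard grid of side $LM^{-1/\kappa}$. Then
\[
\sum_{Q\in\mathcal Q}\iint_{Q\cap\Omega}|v|^{p+3}
\lesssim\NN(CL)\,(1+nL^{-\eps/2})\,\big(M^2+\|h\|_1^2\big).
\]
\end{lemma}

\begin{proof}
Until the last paragraph we work with the solution rescaled by
$\lambda=M^{-1/\kappa}\ge1$. Thus $\MM(v)\le1$ and the cubes have side $L$. The
scaling multiplies $\|h_0\|_1$ by $\lambda^{\kappa-1}\le1$, so Lemma
\ref{interaction} applies. Let $\mathcal T$ be the set of initial times of the
cubes, and take
\[
\ell(t):=L\big(1+L^{-1-\eps/2}\dist(t,\mathcal T)\big)^{1/(1+\eps/2)} .
\]
Then $|\ell'|\le1$ and $\int(\ell^{-1-\eps}+\ell'^2/\ell)\,dt\lesssim nL^{-\eps/2}$.
Also $\ell\sim L$ within distance $L$ of $\mathcal T$. For each $s\in\mathcal T$ we
can therefore choose $t_s\in[s-L,s]$ so that
\begin{equation}\label{times}
\sum_{s\in\mathcal T}\iint_{|x-y|\le8L}m(t_s,x,y)\,dx\,dy\lesssim1+nL^{-\eps/2}.
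\end{equation}

Let $Q$ have initial time $s$ and spatial centre $x_Q$. It lies in the truncated
cone
\[
\Gamma_Q:=\{t\ge t_s,\ |x-x_Q|+t-t_s\le3L\}.
\]
These cones are causally convex and have bounded overlap. Let $\chi$ be a cutoff
with values in $[0,1]$, equal to $1$ for $|x-x_Q|\le3L$, supported in
$|x-x_Q|\le4L$, and with $|\nabla\chi|\lesssim1/L$. Let $v_Q$ be the energy solution
with data $\chi v[t_s]$ at time $t_s$ and forcing $1_{\Gamma_Q}G$. Then $v_Q=v$ on
$\Gamma_Q$.

By \eqref{ball}, $\|v(t_s)\nabla\chi\|_{L^2_x}\lesssim L^{-\eps}$. Hence the energy
and momentum of $v_Q$ for $t\le t_s$ satisfy
\[
E_Q\le\int\chi^2e(t_s)\,dx+CL^{-\eps},\qquad
J_Q=\int\chi^2j(t_s)\,dx+O(L^{-\eps}).
\]
Define $\mu_Q>0$ by
\[
\mu_Q^2:=E_Q^2-|J_Q|^2+\iint_{\Gamma_Q}|G||\partial v|+L^{-\eps}.
\]
Then $\mu_Q\lesssim1$, and \eqref{times} gives
\begin{equation}\label{masses}
\sum_Q\mu_Q^2\lesssim1+nL^{-\eps/2}.
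\end{equation}

If $E_Q+|J_Q|\le\mu_Q$, put $\vartheta=0$. Otherwise boost along $J_Q$ with the
rapidity $\vartheta$ given by $e^\vartheta=(E_Q+|J_Q|)/\mu_Q$. In either case
$e^\vartheta\lesssim1/\mu_Q$, and the initial energy in the new frame is
\[
\tfrac12e^{-\vartheta}(E_Q+|J_Q|)+\tfrac12e^{\vartheta}(E_Q-|J_Q|)\le\mu_Q .
\]
The boost preserves spacetime volume and enlarges $|\partial v_Q|$ by a factor of at
most $e^\vartheta$. So in the new frame $\MM(v_Q)\le C_0\mu_Q$, and $Q$ lies in a
cube of side $O(L/\mu_Q)$.

Now undo the scaling. Suppose first that $C_0\mu_Q\le1$. The boost of
$(v_Q,\Omega\cap\Gamma_Q)$ is admissible, with $\MM\le M_Q:=C_0\mu_QM\le1$. Because
$\kappa<1$, the cube containing $Q$ has side $O(LM_Q^{-1/\kappa})$. By
\eqref{N-def},
\[
\iint_{Q\cap\Omega}|v|^{p+3}\le\NN(CL)\big(M_Q^2+\|1_{\Gamma_Q}h\|_1^2\big).
\]
We sum these bounds using \eqref{masses} and bounded overlap. By \eqref{masses} there
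are only $O(1+nL^{-\eps/2})$ cubes with $C_0\mu_Q>1$. For these we apply
\eqref{N-def} to $(v,\Omega)$ itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
For $T\ge1$ take $L=T^{8/(8+\eps)}$. A cube of side $TM^{-1/\kappa}$ is covered by
$O((T/L)^4)=O(L^{\eps/2})$ grid cubes. Lemma \ref{induct} gives
\[
\NN(T)\le C\,\NN(CT^{8/(8+\eps)}).
\]
After $O(\log\log(10+T))$ iterations the argument of $\NN$ is bounded. By Lemma
\ref{base},
\begin{equation}\label{polylog}
\NN(T)\lesssim\log^C(2+T).
\end{equation}
The theorem follows by scaling to $E=1$ and taking $G=0$ and $\Omega=\R^{1+3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
For small $M$ the pair $(v,\Omega)$ is admissible, and $|\partial v|\le1$ on
$\Omega$. The part of $\Omega$ with $t\ge T-1$ contributes $O(M^2)$, because
$|v|^q\lesssim M|v|^{p+1}$. For dyadic $A\le1$ put
\[
\Omega_A:=\{(t,x):0\le t\le T-1,\ |v(t,x)|\ge A\}.
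\]
Let $\mathcal Q$ be any finite family of $n$ grid cubes of side $LM^{-1/\kappa}$
which lie in $\{t\ge0\}$ and meet $\Omega_A$. Let $\mathcal I$ be the sum in Lemma
\ref{induct}. Each $Q\cap\Omega$ is a box with sides at least $1$. Since $v$ is
Lipschitz there, $\mathcal I\gtrsim nA^{p+7}$. Lemma \ref{induct} and
\eqref{polylog} give
\[
\mathcal I\lesssim M^2\log^C(2+L)\big(1+A^{-p-7}L^{-\eps/2}\mathcal I\big).
\]
Choose $L$ to be a large fixed power of $2/A$, and absorb the last term. As
$\mathcal Q$ was arbitrary,
\[
\iint_{\Omega_A}|v|^{p+3}\lesssim M^2\log^C(2/A).
\]
Multiplying by $A^{q-p-3}$ and summing over $A$ completes the proof.
\end{proof}

\end{document}
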